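\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{Def}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\Gamma}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}
\title{The exceptional set for horocycle flows at prime times}
\author{Claude}
\date{Autonomous unpublished manuscript}

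\begin{abstract}
For every lattice $\G<\PSL_2(\R)$ we show that the horocycles which fail to equidistribute at prime times form a set of Hausdorff dimension zero. When $\G$ is cocompact, all but countably many horocycles are dense at prime times.
\end{abstract}

\maketitle

\section{Introduction}
Let $\G$ be a lattice in $G=\PSL_2(\R)$, let $\mu$ be the invariant probability measure on $X=\G\backslash G$, and let $u_t=\mat1t01$ act on $X$ from the right. By a theorem of Dani and Smillie \cite{DS84}, every orbit $\{xu_t:0\le t\le T\}$ equidistributes as $T\to\infty$ with respect to a measure $\mu_x$. This is the normalized length measure on the orbit if $x$ is periodic, and it is $\mu$ otherwise. Margulis \cite{Mar00} conjectured that a non-periodic orbit remains equidistributed when it is sampled at the primes. We study the set of points where this can fail.

\begin{Def}
A point $x\in X$ is \emph{exceptional} if for some $f\in C_c(X)$ the averages
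$$\Pi_Tf(x)=\frac1{\pi(T)}\sum_{p\le T}f(xu_p)$$
do not converge to $\mu_x(f)$. Writing $v(g)$ for the first column of $g\in\SL_2(\R)$, we put
$$\cE=\{v(g):\G g\text{ is exceptional}\}\subseteq\R^2\setminus\{0\}.$$
\end{Def}

If $x$ is exceptional, so is every point of the horocycle $\{xu_t:t\in\R\}$. The vectors $\pm v(g)$ parametrize the horocycles in $G$, so $\cE$ is the set of exceptional horocycles.

The ergodic theorem along the primes of Bourgain \cite{Bou88} and Wierdl \cite{Wie88} implies that $\cE$ has Lebesgue measure zero. Katz \cite{Kat21} took up the finer problem of the Hausdorff dimension of the exceptional set for sparse horocycle averages. Combining a mean square estimate with a packing argument, he obtained bounds of the form $3-\delta$ for its dimension in $X$. A mean square estimate over $X$ has a natural limit here. There are about $T^3$ essentially different orbit segments of length $T$, and even a variance of order $1/T$ leaves $T^2$ of them undecided.

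For individual non-periodic points, Sarnak and Ubis \cite{SU15} showed for $\G=\PSL_2(\Z)$ that every limit measure of the prime orbit is at most $10\mu$. Streck \cite{Str23} proved such a bound for all lattices. Forni, Kanigowski and Radziwi{\l\l} \cite{FKR24} proved equidistribution along products of two primes for $\PSL_2(\Z)$ and for cocompact arithmetic lattices, using the effective equidistribution theorem of Lindenstrauss, Mohammadi and Wang \cite{LMW22}. Density at prime times was obtained for $\PSL_2(\Z)$ by Kanigowski and Radziwi{\l\l} \cite{KR25} under the Hardy--Littlewood conjecture.

Our main result settles the dimension problem for the primes, for every lattice.

\begin{thm}\label{t:main}
Let $\G<\PSL_2(\R)$ be a lattice. There is $C=C(\G)$ such that the following hold.
\begin{enumerate}
\item The set $\cE$ has Hausdorff dimension zero. In fact, it has zero Hausdorff measure for the gauge function $r\mapsto(\log\frac1r)^{-C}$.
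\item If $\G$ is cocompact, then every sequence $T_n\to\infty$ has a subsequence along which $\Pi_Tf(x)\to\mu(f)$ for all $f\in C(X)$ and all $x$ outside a countable union of horocycles.
\item If $\G$ is cocompact and $O\subseteq X$ is a ball of radius $\epsilon\le\frac12$, then the points $x$ with $xu_p\in O$ for only finitely many primes $p$ lie on at most $\epsilon^{-C}$ horocycles. In particular, $\{xu_p\}$ is dense for all $x$ outside countably many horocycles.
\end{enumerate}
\end{thm}

In the compact case, the bound on the dimension uses only the number of primes up to $T$. For an infinite set $\cN\subseteq\N$, define $\cE(\cN)$ as above with $\cN$ in place of the primes.

\begin{thm}\label{t:general}
Let $\G$ be cocompact. There is $C=C(\G)$ such that, if $\theta>0$ and $|\cN\cap[1,T]|\ge T^{1-\theta}$ for all large $T$, then $\cE(\cN)$ has Hausdorff dimension at most $C\theta$.
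\end{thm}

\begin{rem}
The conjecture of Margulis says that no non-periodic point is exceptional, and we do not prove this. By part (1), the exceptional points form a subset of $X$ of dimension at most one, which is the dimension of a single horocycle. Any smaller bound for the non-periodic exceptional points would therefore be the full conjecture. When $X$ is not compact, the closed horocycles of rational length are exceptional in our sense.
\end{rem}

\begin{rem}
Both theorems come from a large values estimate, Theorem \ref{t:large} below. For compact $X$ it says that a bounded weight on $[0,T]$ can have correlation $\eta$ with only $\eta^{-O(1)}$ essentially different orbit segments, however large $T$ is. Instead of taking one variance over $X$, we take variances over small clusters of nearby orbits, at many scales. Orbits in a cluster drift apart along the flow, as in Ratner's work \cite{Rat83}, and this reduces each variance to the decay of matrix coefficients.
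\end{rem}

\begin{rem}
Parts (2) and (3) also need a power saving for twisted averages along every orbit in $X\times X$ (Proposition \ref{p:twist}). For arithmetic $\G$ these orbits are described effectively in \cite{LMW22}. Our argument uses neither that result nor arithmeticity.
\end{rem}

\section{Preliminaries and notation}
\subsection{Notation}
Implied constants in $\ll$, $\asymp$ and $O(\cdot)$ depend only on $\G$, unless a subscript indicates otherwise. The same holds for $C$, which may change from one statement to the next. We write $e(t)=e^{2\pi it}$, and $\|g\|$ for the largest absolute value of an entry of a matrix $g$. For an interval $I$ we put $\E_I\varphi=|I|^{-1}\int_I\varphi(t)\,dt$, and $\E_T=\E_{[0,T]}$.

\subsection{Coordinates and metrics}
Let $a_y=\operatorname{diag}(\sqrt y,1/\sqrt y)$, so that $u_ta_H=a_Hu_{t/H}$. For $H\ge1$ and $\xi=\mat{\xi_1}{\xi_0}{\xi_2}{-\xi_1}$ in the Lie algebra, let
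$$\|\xi\|_H^2=\xi_0^2+H^2\xi_1^2+H^4\xi_2^2,\qquad P_\xi(t)=\xi_0+2\xi_1t-\xi_2t^2.$$
This norm defines a left invariant Riemannian metric on $G$, and hence a distance $\dist_H$ on $X$, which is nondecreasing in $H$. We call a closed ball for $\dist_H$ an \emph{$H$-ball}. With $\dist=\dist_1$ we have
\begin{equation}\label{e:rescale}
\dist_H(x,y)=H\dist(xa_H,ya_H).
\end{equation}
By \eqref{e:rescale} and the local behaviour of the exponential map, there is $c_0>0$ such that
\begin{equation}\label{e:exp}
\begin{aligned}
&\dist_H(xe^\xi,xe^{\xi'})\ll\|\xi-\xi'\|_H&&\text{if }\|\xi\|_H,\|\xi'\|_H\le H,\\
&y=xe^\xi\text{ for some }\xi\text{ with }\|\xi\|_H\le2\dist_H(x,y)&&\text{if }\dist_H(x,y)\le c_0H.
\end{aligned}
\end{equation}
If $I$ is an interval of length $H$ containing $0$, then $\sup_I|P_\xi|\asymp\|\xi\|_H$. The polynomial $P_\xi$ is the drift between two nearby orbits.

\begin{lem}\label{l:drift}
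If $\|\xi\|_H\le L$, $1\le L\le\sqrt H$ and $|t|\le H$, then $u_{-t}e^\xi u_t=u_{P_\xi(t)}+O(L/H)$, and
$$\dist\big(xe^\xi u_t,\;xu_{t+P_\xi(t)}\big)\ll L^2/H\qquad(x\in X).$$
\end{lem}
\begin{proof}
The matrix $Z=u_{-t}\xi u_t=\mat{\xi_1-\xi_2t}{P_\xi(t)}{\xi_2}{\xi_2t-\xi_1}$ has scalar square $\xi_1^2+\xi_0\xi_2=O(L^2/H^2)$. Hence $e^Z=1+Z+O(L^3/H^2)=u_{P_\xi(t)}+O(L/H)$, and so $u_{-P_\xi(t)}e^Z=1+O(L^2/H)$.
\end{proof}

\subsection{Heights}
For each cusp of $\G$ fix $\sigma\in G$ sending $\infty$ to it, such that the stabilizer of $\infty$ in $\sigma^{-1}\G\sigma$ is $\{u_n:n\in\Z\}$. Let $\hgt(\G g)$ be the maximum of $1$ and of all the numbers $\operatorname{Im}(\sigma^{-1}\gamma g\cdot i)$ with $\gamma\in\G$. We use the following standard facts. For $Y\ge1$, the set $\{\hgt\le Y\}$ is compact and its complement has measure $O(1/Y)$. We have $\hgt(xg)\ll\|g\|^2\hgt(x)$. Finally, there is $c_1>0$ such that
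\begin{equation}\label{e:inj}
g\mapsto xg\text{ is injective on }\{\|g-1\|\le c_1/Y\}\quad\text{if }\hgt(x)\le Y.
\end{equation}
We set
$$r(x,T)=T/\hgt(xa_T).$$
If $X$ is compact, then $\hgt=1$ and $r(x,T)=T$.

\subsection{Mixing and equidistribution}
For smooth $f$ on $X$, let $\cS(f)$ be the sum of $\|Df\|_\infty$ over all monomials $D$ of order at most four in the coordinate basis of the Lie algebra. Then $\cS(f_1f_2)\ll\cS(f_1)\cS(f_2)$ and $\cS(f(\cdot\,u_s))\ll(1+|s|)^8\cS(f)$. We call $f$ \emph{normalized} if it is real, $\mu(f)=0$ and $\cS(f)\le1$.

There is $\beta=\beta(\G)\in(0,\frac12)$ for which the following two estimates hold. The first is the decay of matrix coefficients \cite{Rat87}: for normalized $f$,
\begin{equation}\label{e:mix}
\rho(s):=\int_Xf(x)f(xu_s)\,d\mu(x)\ll(1+|s|)^{-\beta}.
\end{equation}
See \cite{Kat21,Kel16} for its use in bounding the variance of unipotent averages. The second is the effective equidistribution of horocycles, due to Burger \cite{Bur90} for compact $X$ and to Str\"ombergsson \cite[Theorem 1]{Str13} otherwise: for all $x\in X$, $T>0$ and smooth $\psi$,
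\begin{equation}\label{e:equi}
\E_T\,\psi(xu_t)=\mu(\psi)+O\big(\cS(\psi)\,r(x,T)^{-\beta}\big).
\end{equation}

By convolution, the set $\{\hgt>Y\}$ has a smooth majorant $\psi$ with $\cS(\psi)\ll1$ and $\mu(\psi)\ll1/Y$. Applying \eqref{e:equi} to the point $xa_H$ and the length $T/H$ gives
\begin{equation}\label{e:cusp}
\frac1T\big|\{t\in[0,T]:\hgt(xu_ta_H)>Y\}\big|\ll\frac1Y+\Big(\frac H{r(x,T)}\Big)^{\beta}.
\end{equation}

\subsection{Two elementary inequalities}
A nonzero real polynomial $P$ of degree at most two satisfies the Remez inequality
\begin{equation}\label{e:remez}
\big|\{t\in I:|P(t)|\le\epsilon\sup\nolimits_I|P|\}\big|\ll\epsilon^{1/2}|I|.
\end{equation}
Since $\beta<\frac12$, this and \eqref{e:mix} give, for an interval $I\ni0$ of length $H$,
\begin{equation}\label{e:rho}
\E_I|\rho(P_\xi(t))|\ll\|\xi\|_H^{-\beta}.
\end{equation}
We also use the Hal\'asz--Montgomery inequality \cite{Mon71} in the following form.

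\begin{lem}\label{l:HM}
Let $w,\psi_1,\dots,\psi_K$ be vectors of norm at most one in a Hilbert space. If $|\langle w,\psi_i\rangle|\ge\eta$ for all $i$ and $|\langle\psi_i,\psi_k\rangle|\le\eta^2/2$ for $i\ne k$, then $K\le2\eta^{-2}$.
\end{lem}
\begin{proof}
For suitable $|\epsilon_i|=1$ we have $(K\eta)^2\le\|\sum\epsilon_i\psi_i\|^2\le K+K^2\eta^2/2$.
\end{proof}

\section{Proof of main results}
We first show that few orbits in a small cluster can correlate with a given weight. Iterating this over several scales gives the large values theorem, and a variant of it allows us to use Selberg's sieve. We then treat orbits that stay near a short closed horocycle, and deduce the theorems.

In Sections \ref{s:local}--\ref{s:sieve}, $f$ is normalized and $0<\eta\le\frac12$. We put
$$A=\lceil9+33/\beta\rceil,\qquad J=30A,\qquad B=\lceil\eta^{-C_0}\rceil,$$
where $C_0$ is sufficiently large in terms of $\G$. Since $\eta\le\frac12$, constants can be absorbed into powers of $\eta^{-1}$. The implied constants and the constant $C_1$ below do not depend on $C_0$.

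\subsection{Local estimates}\label{s:local}
In this subsection $H\ge B^{A+1}$, and $I$ is an interval of length $H$ containing $0$. Inner products are taken with respect to $\E_I$.

\begin{lem}\label{l:corr}
Let $\hgt(ya_H)\le B$ and $|\alpha|\le B$. Let $P,R_1,R_2$ be real polynomials of degree at most two that are $O(B^2)$ on $I$. Then
$$\E_I\,e(\alpha P(t))f(yu_{t+R_1(t)})f(yu_{t+R_2(t)})=\E_I\,e(\alpha P(t))\rho(R_1(t)-R_2(t))+O(1/B).$$
\end{lem}
\begin{proof}
Split $I$ into intervals $[s,s+H']$ with $H'=H/B^4$. On each of them the three polynomials vary by $O(B^{-2})$. We may therefore replace them by their values at $s$ on both sides, with error $O(1/B)$. The function $\psi(z)=f(zu_{R_1(s)})f(zu_{R_2(s)})$ has $\mu(\psi)=\rho(R_1(s)-R_2(s))$ and $\cS(\psi)\ll B^{32}$. The point $yu_sa_{H'}=ya_Hu_{s/H}a_{B^{-4}}$ has height $O(B^5)$, so $r(yu_s,H')\gg B^{A-9}$. By \eqref{e:equi}, the average of $\psi(yu_t)$ over $[s,s+H']$ is $\mu(\psi)+O(B^{32-\beta(A-9)})$, and this error is $O(1/B)$.
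\end{proof}

On $X\times X$ we use the maximum of the distances in the two coordinates.

\begin{lem}\label{l:local}
There is $C_1=C_1(\G)$ such that each of the following sets is covered by at most $\eta^{-C_1}$ $H$-balls of radius one.
\begin{enumerate}
\item For $y$ with $\hgt(ya_H)\le B$ and measurable $w:I\to[-1,1]$, the set of $z\in X$ with
$$\dist_{H/B}(y,z)\le2,\qquad|\E_I\,w(t)f(zu_t)|\ge\eta/2.$$
\item For $X$ compact, $y_1,y_2\in X$ and $\eta\le|\alpha|\le\eta^{-1}$, the set of $(z_1,z_2)\in X\times X$ with
$$\dist_{H/B}(y_i,z_i)\le2\ \ (i=1,2),\qquad|\E_I\,e(\alpha t)f(z_1u_t)f(z_2u_t)|\ge\eta/2.$$
\end{enumerate}
\end{lem}
\begin{proof}
(1) By \eqref{e:exp} we have $z=ye^\xi$ with $\|\xi\|_{H/B}\le4$, so that $|\xi_0|\le4$ and $\|\xi\|_H\le4B^2$. Put $\psi_\xi(t)=f(yu_{t+P_\xi(t)})$. Lemma \ref{l:drift} gives $f(zu_t)=\psi_\xi(t)+O(1/B)$ on $I$, and hence $|\langle w,\psi_\xi\rangle|\ge\eta/4$. For two such vectors, Lemma \ref{l:corr} and \eqref{e:rho} give
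$$\langle\psi_\xi,\psi_{\xi'}\rangle\ll\|\xi-\xi'\|_H^{-\beta}+1/B.$$
So there is $\Delta=\eta^{-O(1)}$ such that this inner product has modulus at most $\eta^2/32$ when $\|\xi-\xi'\|_H\ge\Delta$. By Lemma \ref{l:HM}, a maximal $\Delta$-separated family of the vectors $\xi$ has at most $32\eta^{-2}$ members. By \eqref{e:exp}, the points $z$ coming from one ball of radius $\Delta$ in the Lie algebra are covered by $O(\Delta^3)$ $H$-balls of radius one.

(2) Write $z_1=y_1e^\xi$ and $z_2=y_2e^{\xi+\zeta}$ in the same way. By Lemma \ref{l:drift}, the integrand is
$$e(\alpha t)f(y_1u_{t+P_\xi(t)})f(y_2u_{t+P_\xi(t)+P_\zeta(t)})+O(1/B).$$
Substitute $s=t+P_\xi(t)$. The Jacobian is $1+O(B^2/H)$, and the endpoints of $I$ move by $O(B^2)$. The values of $P_\xi$ and $P_\zeta$ change by $O(B^4/H)$ between $t$ and $s$. Up to $O(1/B)$, the average therefore equals $\langle w,\psi_{\xi,\zeta}\rangle$, where
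$$w(s)=e(\alpha s)f(y_1u_s),\qquad\psi_{\xi,\zeta}(s)=e(\alpha P_\xi(s))f(y_2u_{s+P_\zeta(s)}).$$
Thus $|\langle w,\psi_{\xi,\zeta}\rangle|\ge\eta/4$. By Lemma \ref{l:corr},
$$\langle\psi_{\xi,\zeta},\psi_{\xi',\zeta'}\rangle=\E_I\,e(\alpha P_{\xi-\xi'}(s))\,\rho(P_{\zeta-\zeta'}(s))+O(1/B).$$
If $\|\zeta-\zeta'\|_H\ge\Delta$, this has modulus at most $\eta^2/32$, as before.

Suppose instead that $\|\zeta-\zeta'\|_H<\Delta$ and $\|\xi-\xi'\|_H\ge\Delta'\ge16$. Since $|\xi_0-\xi_0'|\le8$, one of the nonconstant coefficients of $s\mapsto P_{\xi-\xi'}(Hs)$ has size $\gg\Delta'$. By van der Corput's lemma, the integral of $e(\alpha P_{\xi-\xi'})$ over any subinterval of $I$ is $O(H(\eta\Delta')^{-1/2})$. As $\rho$ is Lipschitz, $\rho\circ P_{\zeta-\zeta'}$ has total variation $O(\Delta)$ on $I$. Integration by parts bounds the inner product by $O(\Delta(\eta\Delta')^{-1/2}+1/B)$. This is at most $\eta^2/32$ for a suitable $\Delta'=\eta^{-O(1)}$ with $\Delta'\ge\Delta$.

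Hence a family of pairs $(\xi,\zeta)$ that is $\Delta'$-separated in the maximum of the two norms has at most $32\eta^{-2}$ members. We finish as in (1).
\end{proof}

\subsection{Passing through the scales}\label{s:scales}
Suppose that $T\ge B^{31A+1}$. Choose $H_0\in[B^A,B^{A+1})$ such that $T/H_0$ is a power of $B$, and put
$$H_j=B^jH_0\quad(0\le j\le J),\qquad M=H_J\in[B^{31A},B^{31A+1}).$$
Let $I_j(t)$ be the interval $[mH_j,(m+1)H_j)$, $m\in\Z$, that contains $t$. These intervals form nested partitions of $[0,T)$. A stopping time argument shows that a large average is often visible at all of these scales at once.

\begin{lem}\label{l:stop}
If $\varphi:[0,T)\to[-1,1]$ is measurable and $\E_T\varphi\ge\eta$, then the set of $t\in[0,T)$ with $\E_{I_j(t)}\varphi\ge\eta/2$ for all $1\le j\le J$ has measure at least $\eta T/2$.
\end{lem}
\begin{proof}
The complement is the disjoint union of the maximal partition intervals on which the average is less than $\eta/2$. It contributes at most $\eta T/2$ to $\int_0^T\varphi$.
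\end{proof}

\begin{lem}\label{l:tree}
For $1\le j\le J$ let $I_j$ be an interval of length $H_j$ containing $0$. Each of the following sets is covered by at most $B^{7A}$ $M$-balls of radius one.
\begin{enumerate}
\item For measurable $w:\R\to[-1,1]$, the set of $z\in X$ such that $\hgt(za_{H_j})\le B$ for $0\le j\le J$ and $|\E_{I_j}w(t)f(zu_t)|\ge\eta/2$ for $1\le j\le J$.
\item For $X$ compact and $\eta\le|\alpha|\le\eta^{-1}$, the set of $(z_1,z_2)\in X\times X$ such that $|\E_{I_j}e(\alpha t)f(z_1u_t)f(z_2u_t)|\ge\eta/2$ for $1\le j\le J$.
\end{enumerate}
\end{lem}
\begin{proof}
Call the set $Z$. By \eqref{e:inj} and a comparison of volumes, $\{\hgt\le B\}$ is covered by $O(H_0^3)$ balls of radius $1/H_0$ for $\dist$. So in both cases \eqref{e:rescale} shows that $Z$ is covered by $O(H_0^6)$ $H_0$-balls of radius one.

Given an $H_{j-1}$-ball of radius one that meets $Z$, choose a point of $Z$ in it. Apply Lemma \ref{l:local} around this point, with $H=H_j$ and $I=I_j$. The part of $Z$ in the ball is then covered by $\eta^{-C_1}$ $H_j$-balls of radius one. After $J$ steps we have $O(B^{6A+6}\eta^{-C_1J})$ balls, which is at most $B^{7A}$ when $C_0$ is large.
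\end{proof}

\subsection{The large values theorem}
We can now prove the estimate on which our results rest.

\begin{thm}\label{t:large}
There is $C=C(\G)\ge1$ with the following property. Let $f$ be normalized, $0<\eta\le\frac12$, $T\ge1$ and $Q=\eta^{-C}$. For every measurable $w:[0,T]\to[-1,1]$, the set
$$\{x\in X:\ r(x,T)\ge Q,\ \ |\E_T\,w(t)f(xu_t)|\ge\eta\}$$
is covered by at most $Q$ $T$-balls of radius $Q$.
\end{thm}

Lemma \ref{l:tree} will show that the orbits in this set often come very close to one another. The next lemma says that distinct orbit segments rarely do. Its proof is the polynomial divergence argument familiar from \cite{Rat83,DM93}.

\begin{lem}\label{l:pairs}
Let $S,Y\ge1$, $\epsilon>0$ and $\dist_S(x,y)\ge1$. Put $\mathcal Z=\{s\in[0,S]:\hgt(xu_s)>Y\}$. Then
$$\big|\{s\in[0,S]:\dist(xu_s,yu_s)\le\epsilon\}\big|\ll(\epsilon Y)^{1/2}S+|\mathcal Z|.$$
\end{lem}
\begin{proof}
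Let $\delta=c_2/Y$, where $0<c_2\le c_1$ is a small constant. We may assume that $\epsilon/\delta$ is small. Lift $x,y$ to $g,h\in\SL_2(\R)$. For $\gamma$ in the preimage of $\G$ in $\SL_2(\R)$, put
$$D_\gamma(s)=\|u_{-s}g^{-1}\gamma hu_s-1\|.$$
This is the maximum of the absolute values of four polynomials of degree at most two. If $\dist(xu_s,yu_s)\le\epsilon$, then $D_\gamma(s)\ll\epsilon$ for some $\gamma$. If $s\notin\mathcal Z$, then by \eqref{e:inj} at most one $\gamma$ has $D_\gamma(s)<\delta$.

We claim that no $D_\gamma$ is less than $\delta$ on all of $[0,S]$. Suppose that one is, and write $g^{-1}\gamma h=\mat abcd$. The upper right entry of the conjugate is $b+(a-d)s-cs^2$, so $|b|$, $S|a-d|$ and $S^2|c|$ are $O(\delta)$. Also $a+d$ is close to $2$, and $(a+d)^2=4+(a-d)^2+4bc$. It follows that $a,d=1+O(\delta/S)$. Thus $a_S^{-1}g^{-1}\gamma ha_S=1+O(\delta/S)$, and $\dist_S(x,y)\ll\delta$. This contradicts the hypothesis when $c_2$ is small.

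Now consider all components $V$ of the sets $\{s\in[0,S]:D_\gamma(s)<\delta\}$, as $\gamma$ varies. There are finitely many, and by the claim $\sup_VD_\gamma=\delta$ for each. By \eqref{e:remez}, the part of $V$ where $D_\gamma\ll\epsilon$ has measure $O((\epsilon Y)^{1/2}|V|)$. The sets $V\setminus\mathcal Z$ are disjoint, so the components with $|V\cap\mathcal Z|\le|V|/2$ have total length at most $2S$. The union of the other components has a subcover of multiplicity at most two, and so has measure at most $4|\mathcal Z|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:large}]
Take $C$ so large that $Q\ge B^{(31A+1)(1+1/\beta)}$. We may assume that the set is nonempty. Then $T\ge Q$, the notation of Section \ref{s:scales} applies, and $(M/Q)^\beta\le1/M$.

Let $x_1,\dots,x_K$ be points of the set with $\dist_T(x_i,x_k)>Q$ for $i\ne k$, at which the correlation has the same sign. It suffices to show that $K\le Q/2$. Replacing $w$ by $-w$ if necessary, we may assume that the sign is positive.

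Let $\cT_i$ be the set of $t\in[0,T)$ that satisfy the conclusion of Lemma \ref{l:stop} for $\varphi(t)=w(t)f(x_iu_t)$ and for which $\hgt(x_iu_ta_{H_j})\le B$ for $0\le j\le J$. By \eqref{e:cusp},
$$|\cT_i|\ge\eta T/2-O(T/B)\ge\eta T/4.$$
Fix $t$, and let $n(t)$ be the number of $i$ with $t\in\cT_i$. The corresponding points $x_iu_t$ lie in the set of Lemma \ref{l:tree}(1) for the weight $w(t+\cdot)$, extended by zero, and the intervals $I_j(t)-t$. By the Cauchy--Schwarz inequality,
$$n(t)^2\le B^{7A}\,\#\{(i,k):\dist_M(x_iu_t,x_ku_t)\le2\}.$$

For $i\ne k$, apply Lemma \ref{l:pairs} to $x_ia_M$ and $x_ka_M$, with $S=T/M$, $\epsilon=2/M$ and $Y=M^{1/3}$. Its hypothesis holds because $\dist_S(x_ia_M,x_ka_M)=\dist_T(x_i,x_k)/M\ge1$. Together with \eqref{e:cusp}, it shows that the pair $(i,k)$ is counted for a proportion $O(M^{-1/3})=O(B^{-10A})$ of the times $t$. Averaging over $t$ gives
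$$(\eta K/4)^2\le\E_T\,n(t)^2\ll B^{7A}K+B^{-3A}K^2.$$
The last term can be absorbed on the left. So $K\ll\eta^{-2}B^{7A}$, and hence $K\le Q/2$.
\end{proof}

\subsection{Twisted averages and the sieve}\label{s:sieve}
In this subsection $X$ is compact. A direct application of Theorem \ref{t:large} to the primes loses a power of $\log T$. We remove this loss by means of the following estimate.

\begin{prop}\label{p:twist}
There is $C_2=C_2(\G)\ge1$ such that, if $T\ge\eta^{-C_2}$ and $\eta\le|\alpha|\le\eta^{-1}$, then
$$|\E_T\,e(\alpha t)f(x_1u_t)f(x_2u_t)|<\eta\qquad\text{for all }x_1,x_2\in X.$$
\end{prop}
\begin{proof}
Take $C_2$ so large that $T\ge B^{(31A+1)(1+7/\beta)}$. Then $(T/M)^\beta\ge M^7$. Suppose that the bound fails. Multiply the integrand by a constant of modulus one to make its average positive, and apply Lemma \ref{l:stop} to the real part. This gives a set $\cT$ of measure at least $\eta T/2$. For some $t_0\in[0,M)$, the set $\cT$ contains at least $\eta T/(2M)$ points $t\in t_0+M\Z$.

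The intervals $I_j=I_j(t)-t$ are the same for all these $t$. So all the pairs $(x_1u_t,x_2u_t)$ lie in a single set of the form in Lemma \ref{l:tree}(2). In particular, the points $x_1u_{t+s}$, for these $t$ and $0\le s\le1$, lie in a union of $B^{7A}$ $M$-balls of radius two.

By \eqref{e:rescale}, the orbit $\{x_1a_Mu_s:0\le s\le2T/M\}$ therefore spends a proportion at least $\eta/(4M)$ of its time in a union of $B^{7A}$ balls of radius $2/M$. This union has a smooth majorant $\psi$ with $\mu(\psi)\ll B^{7A}M^{-3}$ and $\cS(\psi)\ll B^{7A}M^4$. Now \eqref{e:equi} gives $\eta/M\ll B^{7A}M^{-3}$. Since $M\ge B^{31A}$, we get $\eta\ll1/B$, a contradiction.
\end{proof}

We pass from twisted integrals to arithmetic progressions as in \cite[Section 3]{Ven10}, and then use an upper bound sieve as in \cite{SU15}.

\begin{lem}\label{l:sieve}
There are $C_3\ge1$ and $\delta>0$, depending only on $\G$, with the following property. If $W(t)=K^{-1}\sum_{i=1}^K\epsilon_if(x_iu_t)$ with $x_i\in X$ and $\epsilon_i=\pm1$, then for $T\ge2$,
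$$\frac1{\pi(T)}\sum_{p\le T}W(p)^2\le C_3\big(\E_TW^2+T^{-\delta}\big).$$
\end{lem}
\begin{proof}
We may assume that $T$ is large. Take $\eta=T^{-1/C_2}$ and $\theta=\eta^{1/3}$. For a positive integer $q\le\eta^{-1}$, let
$$\kappa(t)=\sum_{m\in\Z}\frac1\theta\max\Big(0,1-\frac{|t-qm|}\theta\Big)=\sum_{k\in\Z}\kappa_k\,e(kt/q).$$
Here $\kappa_0=1/q$, $0\le\kappa_k\le q/(\theta k)^2$ for $k\ne0$, and $\sum_k\kappa_k=1/\theta$. Since $W^2$ is bounded and Lipschitz, $\int_0^T\kappa W^2$ differs from $\sum_{n\le T,\,q\mid n}W(n)^2$ by $O(\theta T+1)$.

The function $W^2$ is an average of functions $\pm f(x_iu_t)f(x_{i'}u_t)$. By Proposition \ref{p:twist}, the terms with $0<|k|\le q/\eta$ contribute at most $\eta T/\theta$ to $\int_0^T\kappa W^2$. The terms with $|k|>q/\eta$ contribute $O(\eta T/\theta^2)$. Hence
$$\sum_{n\le T,\ q\mid n}W(n)^2=\frac Tq\,\E_TW^2+O(\eta^{1/3}T).$$

Let $z=\eta^{-1/12}$. Selberg's weights $(\lambda_m)_{m\le z}$ satisfy $\lambda_1=1$, $|\lambda_m|\le1$ and $\sum\lambda_m\lambda_{m'}/[m,m']\le1/\log z$; see \cite[Chapter 6]{IK04}. Therefore
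$$\sum_{p\le T}W(p)^2\le z+\sum_{n\le T}\Big(\sum_{m\mid n}\lambda_m\Big)^2W(n)^2\le z+\frac{T\,\E_TW^2}{\log z}+O(\eta^{1/6}T).$$
Since $\log z\asymp\log T$ and $\pi(T)\gg T/\log T$, the lemma follows.
\end{proof}

\begin{prop}\label{p:primes}
There is $C=C(\G)$ such that for $T\ge\eta^{-C}$ the set $\{x:|\Pi_Tf(x)|\ge\eta\}$ is covered by at most $\eta^{-C}$ $T$-balls of radius $\eta^{-C}$.
\end{prop}
\begin{proof}
Put $\eta'=\eta^2/(4C_3)$, and let $Q$ be given by Theorem \ref{t:large} for $\eta'$. For large $C$ we have $T\ge Q$ and $T^{-\delta}\le\eta'$. Let $x_1,\dots,x_K$ be points of the set with $\dist_T(x_i,x_k)>2Q$ for $i\ne k$. Form $W$ with $\epsilon_i$ equal to the sign of $\Pi_Tf(x_i)$.

By Theorem \ref{t:large} with $w=W$, at most $Q$ indices $i$ have $|\E_TW(t)f(x_iu_t)|\ge\eta'$. So $\E_TW^2\le\eta'+Q/K$. On the other hand, the average of $W$ over the primes up to $T$ is at least $\eta$. Lemma \ref{l:sieve} now gives $\eta^2\le\eta^2/2+C_3Q/K$, that is, $K\le2C_3Q\eta^{-2}$. A maximal such family gives the cover.
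\end{proof}

\subsection{Orbits near closed horocycles}
When $X$ is not compact, we must also treat the points with small $r(x,T)$. As in \cite{SU15,Str23}, we approximate their orbits by closed horocycles.

Fix a compact set $\Omega\subseteq\SL_2(\R)$ and a normalized $f$. Let $Q$ be large in terms of $\Omega$, let $T\ge Q^{10}$, and let $g\in\Omega$ satisfy $r(\G g,T)<Q$. By the definition of the height, there are a cusp matrix $\sigma$ and $\gamma\in\G$ such that
$$h=\sigma^{-1}\gamma g=\mat abcd,\qquad c^2T^2+d^2=r(\G g,T)<Q.$$
We also have $c^2+d^2\ge1/\hgt(\G g)\gg_\Omega1$. Changing the sign of $h$, and multiplying $\gamma$ on the left by an element of the stabilizer of the cusp, we may assume that
\begin{equation}\label{e:entries}
Q^{-1}\le d\le Q,\qquad|c|\le Q/T,\qquad|b|\le d.
\end{equation}
We fix such a choice for each $g$. Then $a=1/d+O(Q/T)$ and $\|\gamma\|\ll_\Omega Q$. So there are $O_\Omega(Q^2)$ possibilities for $(\sigma,\gamma)$, and
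\begin{equation}\label{e:column}
v(g)=\pm d^{-1}v(\gamma^{-1}\sigma)+O_\Omega(Q^2/T).
\end{equation}

Expand $f(\G\sigma u_sa_y)=\sum_kF_k(y)e(ks)$. Since $\cS(f)\le1$, we have
\begin{equation}\label{e:fourier}
|F_k(y)|\le1,\qquad|yF_k'(y)|\le1,\qquad|F_k(y)|\le(ky)^{-2}\quad(k\ne0\text{ in the last bound}).
\end{equation}
Put $\ell(t)=ct+d$, and define the slowly varying function $f_g(t)=F_0(\ell(t)^{-2})$.

\begin{prop}\label{p:closed}
For every measurable $w:[0,T]\to[-1,1]$, the set of $v(g)$ with
$$g\in\Omega,\qquad r(\G g,T)<Q,\qquad\big|\E_T\,w(t)\big(f(\G gu_t)-f_g(t)\big)\big|\ge1/Q$$
is covered by at most $Q^{61}$ discs of radius $Q^{61}/T$.
\end{prop}
\begin{proof}
We use the fact that a real linear function $\lambda$ satisfies $|\lambda(t)|\ge\theta|\lambda(0)|$ on $[0,T]$ outside an interval of length at most $4\theta T$.

Let $\phi(t)=(at+b)/\ell(t)$, so that $\phi'=\ell^{-2}$. Then
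$$hu_t=\pm\,u_{\phi(t)}\,a_{\ell(t)^{-2}}\mat10{c/\ell(t)}1.$$
Let $\chi$ be the indicator function of $\{t\in[0,T]:|\ell(t)|\ge Q^{-3}\}$. By \eqref{e:entries}, it vanishes on a set of measure at most $4T/Q^2$. On its support we have $|\ell|\le2Q$ and $|c/\ell|\le Q^{-2}$. There \eqref{e:fourier} gives
$$f(\G gu_t)-f_g(t)=\sum_{0<|k|\le Q^6}F_k(\ell(t)^{-2})\,e(k\phi(t))+O(Q^{-2}).$$
So for each $g$ in the statement there is $0<|k|\le Q^6$ such that $\psi_g=\chi F_k(\ell^{-2})e(k\phi)$ satisfies $|\langle w,\psi_g\rangle|\ge Q^{-8}$. The inner product is now taken with respect to $\E_T$.

Fix $(\sigma,\gamma,k)$; there are at most $Q^9$ choices. Consider two elements $g,\tilde g$ with these data, and put $D=|d-\tilde d|$ and $\theta=Q^{-17}$. Outside two intervals of total length at most $8\theta T$, we have $|\ell-\tilde\ell|\ge\theta D$ and $|\ell+\tilde\ell|\ge\theta/Q$. The rest of the support of $\chi\tilde\chi$ splits into $O(1)$ intervals on which the rational function
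$$\phi'-\tilde\phi'=(\tilde\ell-\ell)(\tilde\ell+\ell)(\ell\tilde\ell)^{-2}$$
is monotone and has size $\gg\theta^2DQ^{-5}$. By \eqref{e:fourier}, the amplitude $F_k(\ell^{-2})\overline{F_k(\tilde\ell^{-2})}$ has total variation $O(\log Q)$ on each of them. The first derivative test gives
$$\langle\psi_g,\psi_{\tilde g}\rangle\ll Q^{-17}+Q^{40}/(DT).$$
If $D\ge Q^{57}/T$, the inner product therefore has modulus at most $Q^{-16}/2$. By Lemma \ref{l:HM}, the values of $d$ lie in at most $2Q^{16}$ intervals of length $2Q^{57}/T$. The result now follows from \eqref{e:entries} and \eqref{e:column}.
\end{proof}

\subsection{Conclusion}
We first convert $T$-balls into discs. Let $\Omega\subseteq\SL_2(\R)$ be compact, let $T$ be large, and let $1\le Q\le\sqrt T/4$. Suppose that $g_0,g\in\Omega$ project into the same $T$-ball of radius $Q$. By \eqref{e:exp}, $g=\pm\gamma g_0e^\xi$ with $\gamma\in\G$ and $\|\xi\|_T\le4Q$. Lemma \ref{l:drift} gives $e^\xi=u_{\xi_0}+O(Q/T)$. Hence $\|\gamma\|\ll_\Omega Q$ and $v(g)=\pm\gamma v(g_0)+O_\Omega(Q^2/T)$. We conclude that
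\begin{equation}\label{e:discs}
\begin{gathered}
\text{the vectors $v(g)$, for $g\in\Omega$ above a given $T$-ball of radius $Q$,}\\
\text{lie in $O_\Omega(Q^2)$ discs of radius $O_\Omega(Q^2/T)$.}
\end{gathered}
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:main}]
(1) Fix $\Omega$, a normalized $f$, and $\epsilon\in(0,1)$. Let $w$ be the indicator function of $\bigcup_{p\le T}(p-\epsilon,p]$, and let $\nu_T$ be the probability measure $w(t)\,dt/(\epsilon\pi(T))$. For every $x\in X$ and every bounded measurable $\varphi$,
\begin{equation}\label{e:thicken}
\Big|\Pi_Tf(x)-\int f(xu_t)\,d\nu_T\Big|\le\epsilon,\qquad\Big|\int\varphi\,d\nu_T\Big|\ll\frac{\log T}\epsilon\,|\E_T\,w\varphi|.
\end{equation}
For large $T$, take $\eta=(\log T)^{-2}$ and $Q=\eta^{-C}$ as in Theorem \ref{t:large}. Let $\mathcal D_T$ be the union of the discs given by Theorem \ref{t:large} and \eqref{e:discs} for the weight $w$, and of those given by Proposition \ref{p:closed} for the weights $w$ and $1$. It is contained in a union of at most $(\log T)^{C_4}$ discs of radius $T^{-1/2}$, where $C_4$ depends only on $\G$.

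We claim that, uniformly for $x=\G g$ with $g\in\Omega$ and $v(g)\notin\mathcal D_T$,
\begin{equation}\label{e:compare}
|\Pi_Tf(x)-\E_Tf(xu_t)|\le\epsilon+o(1)\qquad(T\to\infty).
\end{equation}
If $r(x,T)\ge Q$, then $|\E_Tw(t)f(xu_t)|<\eta$, and \eqref{e:compare} follows from \eqref{e:thicken} and \eqref{e:equi}.

If $r(x,T)<Q$, then Proposition \ref{p:closed} and \eqref{e:thicken} reduce \eqref{e:compare} to the estimate $\int f_g\,d\nu_T-\E_Tf_g=o(1)$. This is trivial when $c=0$, since $f_g$ is then constant. Otherwise, by \eqref{e:fourier}, the function $s\mapsto f_g(Ts)$ is bounded by one and has derivative at most $2/|s-s_0|$ in modulus, where $s_0=-d/(cT)$. So for each $\theta>0$ these functions are uniformly Lipschitz on both sides of an interval of length $2\theta$. By the prime number theorem, the distribution function of $\nu_T$, rescaled to $[0,1]$, converges uniformly to that of Lebesgue measure. The difference is therefore $O(\theta)+o(1)$ for every $\theta$, uniformly in $g$. This proves \eqref{e:compare}.

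Now take $T_m=e^{\sqrt m}$. The series
$$\sum_m(\log T_m)^{C_4}\big(\log T_m^{1/2}\big)^{-C_4-3}$$
converges. So $\limsup_m\mathcal D_{T_m}$ is null for the Hausdorff measure with gauge $(\log\frac1r)^{-C_4-3}$. Suppose that $g\in\Omega$ and that $v(g)$ is outside this set. Then \eqref{e:compare} holds along $T_m$. It then holds for all $T\to\infty$, because $T_{m+1}/T_m$ and $\pi(T_{m+1})/\pi(T_m)$ tend to one.

Take the union of these null sets as $\Omega$ runs through a countable exhaustion of $\SL_2(\R)$, $\epsilon$ through a sequence tending to zero, and $f$ through the normalizations of a countable family of smooth functions dense in $C_c(X,\R)$. Outside this union, $\Pi_Tf(x)-\E_Tf(xu_t)\to0$ for all $f\in C_c(X)$. Since $\E_Tf(xu_t)\to\mu_x(f)$ by \cite{DS84}, part (1) follows.

(2) If $x$ and $y$ lie on different horocycles, then $\dist_T(x,y)\to\infty$. Indeed, otherwise this distance is bounded, by monotonicity. Then \eqref{e:exp} gives $y=xe^{\xi(T)}$ with $\|\xi(T)\|_T$ bounded. A limit point $\xi$ of the $\xi(T)$ has $\xi_1=\xi_2=0$, so $y=xu_{\xi_0}$. Combining this with Proposition \ref{p:primes}, we obtain the following for normalized $f$ and $0<\eta\le\frac12$.

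\smallskip
\noindent$(*)$ \emph{If $x_1,\dots,x_K$ lie on distinct horocycles, and there are arbitrarily large $T$ with $|\Pi_Tf(x_i)|\ge\eta$ for all $i$, then $K\le\eta^{-C}$.}
\smallskip

Fix $f$, $\eta$ and a sequence $T_n\to\infty$. If some $x_1$ has $|\Pi_{T_n}f(x_1)|\ge\eta$ for infinitely many $n$, pass to the subsequence of these $n$. If the same happens along the new sequence for a point $x_2$ on another horocycle, pass to a subsequence again, and continue in this way. By $(*)$ the process stops. We are left with a subsequence and finitely many horocycles such that, for each $x$ off these horocycles, $|\Pi_Tf(x)|<\eta$ for all large $T$ in the subsequence. A diagonal argument over $\eta=1/2,1/3,\dots$ and the countable family of functions used in (1) gives part (2).

(3) Choose a smooth $\psi\ge0$ supported in $O$, with $\cS(\psi)\le\frac12$ and $\mu(\psi)\gg\epsilon^7$. Then $f=\psi-\mu(\psi)$ is normalized. If $xu_p\in O$ for only finitely many $p$, then $\Pi_Tf(x)\to-\mu(\psi)$. Applying $(*)$ with $\eta=\mu(\psi)/2$ gives the first assertion. The second follows on letting $O$ run through a countable base of balls.
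\end{proof}

\begin{proof}[Proof of Theorem \ref{t:general}]
Let $C$ be the constant of Theorem \ref{t:large}. We show that the dimension is at most $20C\theta$. This is trivial unless $\theta<1/(10C)$, which we assume.

Fix $\Omega$, $f$ and $\epsilon$ as above. Let $w$ be the indicator function of the union of the intervals $(n-\epsilon,n]$ with $n\in\cN\cap[1,T]$, and apply Theorem \ref{t:large} with $\eta=T^{-2\theta}$. By \eqref{e:discs}, for large $T$ there are $O_\Omega(T^{6C\theta})$ discs of radius $T^{-1/2}$ with the following property. If $g\in\Omega$ and $v(g)$ lies in none of them, then the average of $f(\G gu_n)$ over $n\in\cN\cap[1,T]$ has modulus at most $\epsilon+T^{-\theta}/\epsilon$.

Let $T_m$ be the $\lfloor e^{\sqrt m}\rfloor$-th element of $\cN$. The ratio of consecutive indices tends to one, so it suffices to control the averages along $T_m$. Since $T_m\ge\lfloor e^{\sqrt m}\rfloor$, the series $\sum_mT_m^{6C\theta-s/2}$ converges for every $s>12C\theta$. The limsup set of the discs therefore has dimension at most $12C\theta$. Taking a countable union over $\Omega$, $f$ and $\epsilon$ completes the proof.
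\end{proof}

\end{document}
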